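# A Crossing Number Bound for Systoles and Characterising Slopes

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The **systole** $\operatorname{sys}(M)$ of a hyperbolic 3-manifold $M$ is the length of its shortest closed geodesic. Write $\ell(P)$ for the total length of the relators in a finite presentation $P$. The following theorem originates with White [Wh]; see Agol and Liu [AL] for the linear form.

**Theorem 1.0 (White, Agol–Liu).** *There is a constant $R_0$ such that $\operatorname{diam}(M)\le R_0\,\ell(P)$ for every closed orientable hyperbolic 3-manifold $M$ and every presentation $P$ of $\pi_1(M)$.*

A very short geodesic of length $l$ is the core of a tube of radius at least about $\frac12\log(1/l)$. So Theorem 1.0 gives a lower bound for the systole which is exponentially small in $\ell(P)$. Agol and Liu extend the method to knot exteriors, and Scull [Sc] has a weaker bound, valid in all dimensions, in terms of a triangulation. For presentations and triangulations the exponential rate is correct, as Dehn fillings with Fibonacci coefficients show; see [GHHT, Conjecture 1.1.7] for the conjectured extremal manifolds.

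For links measured by their crossing number $c(L)$, there has been a wide gap. To our knowledge nothing better than the exponential bound was available, whereas the twist knots have systole of order $c^{-2}$. We close this gap.

**Theorem 5.2.** *There is a universal constant $R$ such that every hyperbolic link $L$ satisfies*
$$\operatorname{sys}(S^3-L)\ \ge\ \frac1{(R\,c(L))^2}.$$

The full statement bounds a sum over all short geodesics, and applies to every hyperbolic JSJ piece of a link exterior. This generality lets us settle a second problem. A slope $p/q$ is **characterising** for a knot $K$ if the oriented manifold obtained by $p/q$ surgery on $K$ arises by $p/q$ surgery on no other knot. Following work of Lackenby [La], Sorya [Sor] proved that all slopes with $|q|$ sufficiently large are characterising. Sorya and Wakelin [SW] found an explicit threshold in terms of the geometry of the JSJ pieces. The earlier systole bounds convert it into a threshold which is at best exponential in $c(K)$. We obtain the correct order.

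**Theorem 5.5.** *There is a universal constant $R'$ such that, for every nontrivial knot $K$, every slope $p/q$ with $|q|>R'c(K)$ is characterising for $K$.*

Both theorems are sharp up to the constants, which we do not compute.

Here is the plan of the proof. White's idea, which builds on Cooper's volume bound [Co], is to straighten a small complex and compare its triangles, each of area at most $\pi$, with the long meridian of a Margulis tube. The comparison in [Wh] and [AL] ends with a determinant estimate, and that is the source of the exponential. We end with a linking estimate. A deep tube carries two bounded closed 2-forms whose linking number in $S^3$ is very large. After straightening, this number is a simplicial cup product, up to a bounded error per tetrahedron. In a triangulation built from a diagram, the cup product is at most a constant times the number of crossings.

Several other ideas are borrowed. The linking number of two forms is Whitehead's integral for the Hopf invariant. Bounding it by means of a small primitive goes back to Gromov; see [Gu]. Vertical cones over a diagram are used by Freedman and He [FH], and by Adams et al. [ACFGK], whose bounds on the cusp of a hyperbolic knot are the closest earlier results. Straightening across JSJ tori follows Soma [Som]. Computations like Lemma 4.1 occur in bounded cohomology; see [Ma].

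Section 2 builds the triangulation, and Section 3 sets up the straightening and recalls the geometry of tubes. Section 4 proves the linking estimate. Section 5 deduces the two theorems, together with a version for maps of nonzero degree.

## 2. The Diagram and its Triangulation

All links below are nontrivial and non-split, so every diagram is connected and has a crossing. We write $N(L)$ for a closed regular neighbourhood of $L$ and $X_L$ for the exterior. Cochains have real coefficients, and $\|\cdot\|$ is the supremum norm.

If the vertices of a triangulation are ordered, the **front edge** of a tetrahedron joins its first two vertices. The cup product of a 1-cochain and a 2-cochain is
$$(A\cup B)[x_0,x_1,x_2,x_3]=A[x_0,x_1]\,B[x_1,x_2,x_3].$$

**Proposition 2.0 (Bounded Filling).** *There is a universal constant $C_0$ such that for every link $L$ there is a triangulation $\mathcal T$ of $S^3$, with ordered vertices, satisfying the following.*

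*(i) $\mathcal T$ has at most $C_0\,c(L)$ tetrahedra.*

*(ii) $N(L)$ and $X_L$ are subcomplexes.*

*(iii) For every 1-cochain $A$ there is a 0-cochain $u$ such that $|(A-\delta u)(e)|\le C_0\|\delta A\|$ for every front edge $e$.*

**Proof.** A minimal diagram is a connected 4-valent graph in $S^2$ with $c=c(L)$ vertices. Cone off each face and subdivide barycentrically twice. This gives a simplicial triangulation $\Delta$ of $S^2$ with $144c$ triangles, in which each edge of the diagram consists of four edges.

Triangulate $S^2\times[0,3]$ by cutting each prism $\tau\times[j,j+1]$ into three tetrahedra, using an ordering of the vertices of $\Delta$. The link can be placed in the 1-skeleton. It follows the diagram at height 1, except that at each crossing the two adjacent edges of the over-strand are raised to height 2 and joined to the rest by vertical edges.

Subdivide barycentrically twice more, so that the simplices meeting $L$ form a regular neighbourhood. Then cone off $S^2\times\{3\}$ to a vertex $p_+$ and $S^2\times\{0\}$ to a vertex $p_-$. Order the vertices with $p_+$ and $p_-$ last. Now (i) and (ii) hold, and every front edge lies in $S^2\times[0,3]$.

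For a simplex $\sigma$ of $\Delta$, let the **column** $C(\sigma)$ be the union of $\sigma\times[0,3]$ and the cone from $p_+$ over $\sigma\times\{3\}$. It is a contractible subcomplex with a universally bounded number of simplices. For each vertex $x$ of $S^2\times[0,3]$, choose a simple edge path $\gamma_x$ from $p_+$ to $x$ in the smallest column containing $x$. Put $u(x)=A(\gamma_x)$ and $u(p_\pm)=0$.

A front edge $e=[x,y]$ lies in some column, and that column contains the 1-cycle $z_e=\gamma_x+e-\gamma_y$. Only finitely many combinatorial types of column and cycle can occur. Hence $z_e$ bounds a 2-chain of universally bounded $\ell^1$-norm. Since $(A-\delta u)(e)=A(z_e)$, this proves (iii). $\square$

**Corollary 2.1 (Bounded Cup Product).** *If $A$ is a 1-cochain and $B$ is a 2-cocycle on $\mathcal T$, then*
$$|\langle A\cup B,[S^3]\rangle|\le C_0^2\,c(L)\,\|\delta A\|\,\|B\|.$$

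**Proof.** As $\delta u\cup B=\delta(u\cup B)$, we may replace $A$ by $A-\delta u$. Each tetrahedron then contributes at most $C_0\|\delta A\|\|B\|$. $\square$

## 3. Geometric Preliminaries

**Definition 3.0.** A **hyperbolic piece** of a link exterior $X$ is a compact connected submanifold $Z\subset\operatorname{int}X$, bounded by tori which are incompressible in $X$, whose interior $Z^\circ$ has a complete hyperbolic metric of finite volume.

After a slight shrinking, the exterior of a hyperbolic link is an example, and so is any hyperbolic JSJ piece.

Fix such a $Z$. Let $\omega,\omega'$ be closed 2-forms with compact support in $Z^\circ$, and let $\|\omega\|$ denote the supremum of the hyperbolic norm of $\omega$. Extend both forms by zero to $S^3$, and choose a 1-form $\alpha$ on $S^3$ with $d\alpha=\omega$. The **linking number**
$$\operatorname{Lk}(\omega,\omega')=\int_{S^3}\alpha\wedge\omega'$$
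is bilinear and does not depend on $\alpha$.

Choose disjoint open horospherical cusp neighbourhoods in $Z^\circ$ whose closures miss the supports of $\omega$ and $\omega'$. Let $E$ be their union with $X-Z^\circ$. This is an open subset of $X$ containing $\partial X$. Let $\widetilde X$ be the universal cover of $X$ and $\widetilde E$ the preimage of $E$. We use the same symbols for forms and their lifts.

The tori bounding $Z$ and $E$ lift to planes, each of which separates $\widetilde X$. By van Kampen's theorem, the components of $\widetilde E$ are simply connected. The components $H_v$ of the preimage of $Z^\circ$ are copies of $\mathbb H^3$. The components of $\widetilde X-H_v$ correspond to the planes in the frontier of $H_v$, and hence to the parabolic fixed points on $\partial_\infty H_v$.

For $x\in\widetilde X$, put $x_v=x$ if $x\in H_v$. Otherwise let $x_v$ be the parabolic point corresponding to the component of $\widetilde X-H_v$ which contains $x$. Write $[x_0,\dots,x_k]_v$ for the straight simplex in $H_v$ with vertices $(x_0)_v,\dots,(x_k)_v$.

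Every form that we integrate over these simplices vanishes on the chosen horoballs, so Stokes' theorem applies even when some vertices are ideal. A component of $\widetilde E$ meets $H_v$ in at most one horoball, and horoballs are convex. Therefore:

$(*)$ *If $x_0,\dots,x_k$ lie in one component of $\widetilde E$, then each $[x_0,\dots,x_k]_v$ is either a point or lies in a single chosen horoball together with its centre.*

**Lemma 3.1 (Bounded Area).** *Let $x,y,z\in\widetilde X$. Only finitely many $v$ have $x_v\ne y_v$, and there is at most one $v$ for which $x_v,y_v,z_v$ are distinct. Consequently*
$$b(x,y,z)=\sum_v\int_{[x,y,z]_v}\omega$$
*satisfies $|b|\le\pi\|\omega\|$.*

**Proof.** A path from $x$ to $y$ meets only finitely many $H_v$, and $x_v=y_v$ for all the others.

Let $v\neq w$. Let $\xi$ be the parabolic point of $H_v$ facing $H_w$, and $\eta$ the parabolic point of $H_w$ facing $H_v$. If $p_v\ne\xi$, then $p$ can be joined to $H_v$ without meeting $H_w$, so $p_w=\eta$. Thus two of any three points have the same image at $v$ or the same image at $w$. The last assertion follows because a straight triangle has area at most $\pi$. $\square$

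We define $b'$ in the same way from $\omega'$.

**Lemma 3.2 (Straight Primitive).** *There is a $\pi_1(X)$-invariant function $a:\widetilde X\times\widetilde X\to\mathbb R$ with these properties.*

*(i) $a(x,y)+a(y,z)-a(x,z)=b(x,y,z)$.*

*(ii) If $x$ and $y$ lie in one component of $\widetilde E$, then $a(x,y)$ is the integral of $\alpha$ along any path from $x$ to $y$ in that component.*

*(iii) For fixed $x$, the function $a(x,\cdot)$ is smooth on each $H_v$, and its differential there is $\alpha+\rho_x$, where $|\rho_x|\le\|\omega\|$.*

**Proof.** The form $\alpha$ is closed near the closure of $\widetilde E$, whose components are simply connected. So there is a smooth function $F$ on $\widetilde X$ such that $\beta=\alpha-dF$ vanishes on $\widetilde E$. Set
$$a(x,y)=F(y)-F(x)+\sum_v\int_{[x,y]_v}\beta .$$

We claim that $a$ does not depend on $F$. Two choices differ by a function $h$ which is locally constant on $\widetilde E$. Extend $h$ to each parabolic point by its value on the corresponding horoball. The two versions of $a$ then differ by
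$$D(x,y)=h(y)-h(x)-\sum_v\bigl(h(y_v)-h(x_v)\bigr).$$
We have $D(x,z)=D(x,y)+D(y,z)$. Also $D(x,y)=0$ when $x$ and $y$ lie in the same $H_v$, and, by $(*)$, when they lie in the same component of $\widetilde E$. These sets form an open cover of the connected space $\widetilde X$, so $D=0$.

A translate of $F$ is another admissible choice, so $a$ is invariant. Property (i) is Stokes' theorem, and (ii) follows from $(*)$.

For $p\in H_v$, the only terms of $a(x,p)$ which depend on $p$ are $F(p)$ and $\int_{[x,p]_v}\beta$. Both are smooth. For $p,q\in H_v$ we have $a(p,q)=\int_{[p,q]_v}\alpha$, so (i) gives
$$a(x,q)-a(x,p)-\int_{[p,q]_v}\alpha=-\int_{[x,p,q]_v}\omega .$$
The area of a hyperbolic triangle is at most the length of any one of its sides. Thus the right side has absolute value at most $\|\omega\|\,d(p,q)$, and (iii) follows on letting $q$ tend to $p$. $\square$

We also need some standard facts about tubes. Fix $\epsilon<1$ smaller than the Margulis constant of $\mathbb H^3$, and put $\epsilon_0=(\epsilon/27)^2$. Closed geodesics are taken to be primitive and unoriented. We write $l(\gamma)$ for the length of a geodesic, and $|\sigma|$ for the length of a slope $\sigma$ on a flat torus.

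**Lemma 3.3 (Boundary Torus).** *The closed geodesics $\gamma$ in $Z^\circ$ with $l(\gamma)<\epsilon_0$ are the cores of disjoint embedded tubes $U_\gamma$ of radius at least $2$. Every slope on $\partial U_\gamma$ has length at least $\epsilon$, and the meridian $\mu$ satisfies $l(\gamma)^{-1/2}\le|\mu|/\epsilon$.*

**Proof.** Let $U_\gamma$ be the Margulis tube about $\gamma$ in the set of points lying on an essential loop of length at most $\epsilon$; see [BP]. Let $r$ be its radius, and put $l=l(\gamma)$.

By Dirichlet's theorem, some power $\gamma^k$ with $1\le k\le l^{-1/2}$ has rotation angle at most $2\pi l^{1/2}$ modulo $2\pi$. It moves every point within distance 2 of its axis by at most $(\cosh2+2\pi\sinh2)\,l^{1/2}<\epsilon$. Hence $r\ge2$.

The meridian has length $2\pi\sinh r>\epsilon$. Every other slope is essential in $Z^\circ$, and so has length at least $\epsilon$. Therefore
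$$\frac{\sqrt3}{2}\,\epsilon^2\le\operatorname{Area}(\partial U_\gamma)=2\pi l\sinh r\cosh r\le \frac{l\,|\mu|^2}{\pi},$$
which gives the last assertion. $\square$

## 4. Bounds on Linking

We keep the notation of Section 3. An invariant function of $k+1$ points of $\widetilde X$ defines a singular $k$-cochain on $X$: lift a simplex and evaluate at its vertices. Put
$$\theta(x_0,x_1,x_2,x_3)=\sum_v\int_{[x_0,x_1,x_2,x_3]_v}\alpha\wedge\omega'.$$
By Stokes' theorem $\theta$ is a cocycle, and by $(*)$ it vanishes on simplices in $E$. In particular it defines a class in $H^3(X,\partial X)$.

**Lemma 4.0 (Fundamental Class).** $\langle\theta,[X,\partial X]\rangle=\operatorname{Lk}(\omega,\omega')$.

**Proof.** Choose a fundamental cycle $z_1+z_2$ with $z_1$ supported in $Z^\circ$ and $z_2$ supported in $E$. Then $\theta(z_2)=0$, and $z_1$ is a fundamental cycle of $Z^\circ$ relative to the cusp neighbourhoods. The number $\theta(z_1)$ is the integral of $\alpha\wedge\omega'$ over the straightening of $z_1$ in $Z^\circ$.

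Since horoballs are convex, the straightening represents the same relative class as $z_1$. The form $\alpha\wedge\omega'$ vanishes on the cusp neighbourhoods and outside $Z^\circ$. So $\theta(z_1)=\int_{S^3}\alpha\wedge\omega'$. $\square$

**Lemma 4.1 (Bounded Error).** *There is an invariant function $J$ of three points, vanishing on triples in one component of $\widetilde E$, such that*
$$\bigl|(\theta-\delta J)(x_0,x_1,x_2,x_3)-a(x_0,x_1)\,b'(x_1,x_2,x_3)\bigr|\le11\,\|\omega\|\|\omega'\|.$$

**Proof.** Put
$$J(x,y,z)=\sum_v\int_{[x,y,z]_v}a(x,\cdot)\,\omega'.$$
This is invariant, and it has the required vanishing property by $(*)$.

Let $\sigma_v=[x_0,x_1,x_2,x_3]_v$. Apply Stokes' theorem to the form $a(x_0,\cdot)\,\omega'$ on $\sigma_v$, use Lemma 3.2(iii), and sum over $v$. This gives
$$\theta(x_0,x_1,x_2,x_3)=\sum_v\int_{\partial\sigma_v}a(x_0,\cdot)\,\omega'-\sum_v\int_{\sigma_v}\rho_{x_0}\wedge\omega'.$$
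By Lemma 3.1, at most one $\sigma_v$ has four distinct vertices, and a straight tetrahedron has volume less than $1.02$. So the last sum has absolute value at most $1.02\,\|\omega\|\|\omega'\|$.

In the first sum, the three faces containing $x_0$ give the corresponding three terms of $\delta J$. On the remaining face, Lemma 3.2(i) gives
$$a(x_0,p)=a(x_1,p)+a(x_0,x_1)-b(x_0,x_1,p).$$
The first term on the right contributes $J(x_1,x_2,x_3)$, which completes $\delta J$. The second contributes $a(x_0,x_1)\,b'(x_1,x_2,x_3)$. By Lemma 3.1, the third contributes at most $\pi^2\|\omega\|\|\omega'\|$ in absolute value. Finally, $1.02+\pi^2<11$. $\square$

We can now prove the central estimate. The most important case is that in which $f$ is the identity.

**Theorem 4.2 (Bounded Linking).** *There is a universal constant $C_1$ with the following property. Let $L$ and $L'$ be links, and let $f:S^3\to S^3$ be a map of degree $d$ with $f(X_L)\subset X_{L'}$ and $f(N(L))\subset N(L')$. Let $Z$ be a hyperbolic piece of $X_{L'}$. Then all closed 2-forms $\omega,\omega'$ with compact support in $Z^\circ$ satisfy*
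$$|d|\,|\operatorname{Lk}(\omega,\omega')|\le C_1\,c(L)\,\|\omega\|\,\|\omega'\|.$$

**Proof.** Use the constructions above with $X=X_{L'}$. Let $\mathcal T$ be the triangulation given by Proposition 2.0 for $L$.

Define a 1-cochain $A$ on $\mathcal T$ as follows. For an edge $e$ in $X_L$, let $A(e)$ be the value of $a$ on $f(e)$. For an edge $e$ in $N(L)$, let $A(e)=\int_{f(e)}\alpha$. This integral makes sense for continuous $f$, because $\alpha$ is closed near $N(L')$. The two definitions agree on $\partial X_L$ by Lemma 3.2(ii).

The coboundary $\delta A$ vanishes on triangles of $N(L)$. On a triangle $\tau$ of $X_L$ it equals the value of $b$ on $f(\tau)$. Hence $\|\delta A\|\le\pi\|\omega\|$. Define $A'$ in the same way from $\omega'$, and put $B=\delta A'$. Then $B$ is a cocycle which vanishes on $N(L)$, is given by $b'$ on $X_L$, and satisfies $\|B\|\le\pi\|\omega'\|$.

Let $z$ be the fundamental cycle of $(X_L,\partial X_L)$ formed by the ordered tetrahedra of $\mathcal T$. By Lemma 4.0,
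$$\theta(f_*z)=d\cdot\operatorname{Lk}(\omega,\omega').$$
Also $\delta J(f_*z)=0$, because $\partial f_*z$ lies in $\partial X_{L'}$. Summing Lemma 4.1 over the tetrahedra of $X_L$ gives
$$\bigl|d\cdot\operatorname{Lk}(\omega,\omega')-\langle A\cup B,[S^3]\rangle\bigr|\le11\,C_0\,c(L)\,\|\omega\|\|\omega'\|.$$
Corollary 2.1 now proves the theorem with $C_1=11C_0+\pi^2C_0^2$. $\square$

## 5. Proof of Main Theorem

A torus $T\subset S^3$ separates $S^3$ into two sides $V_0$ and $V_1$. The Mayer–Vietoris sequence gives $H_1(T)\cong H_1(V_0)\oplus H_1(V_1)$, with each summand infinite cyclic. So $H_1(T)$ has a basis $\mu,\lambda$ in which $\mu$ is null-homologous in $V_0$ and $\lambda$ is null-homologous in $V_1$. We call these the **natural slopes** of $T$. On the boundary of a tube, they are the meridian and the Seifert longitude of the core.

**Definition 5.0.** A **collar** in a hyperbolic piece $Z$ is an embedded copy of $T\times(0,1)$ in $Z^\circ$, where $(T,g)$ is a flat torus, on which the hyperbolic metric is at least $dt^2+\frac1{16}g$. The lengths of its natural slopes are measured in $g$.

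There are two examples. In a tube of radius $r\ge2$, the points at distance between $r-1$ and $r$ from the core form a collar, with $g$ the metric on the boundary of the tube. This holds because $\sinh(r-1)\ge\frac14\sinh r$ and $\cosh(r-1)\ge\frac14\cosh r$. In a maximal cusp, the points at depth between 0 and 1 form a collar, with $g$ the metric on the cusp torus.

**Proposition 5.1 (Short Slopes).** *Let $f$, $d$ and $Z$ be as in Theorem 4.2. If finitely many disjoint collars in $Z$ have natural slopes $\mu_i,\lambda_i$, then*
$$|d|\sum_i|\mu_i|\,|\lambda_i|\le C_2\,c(L),\qquad\text{where } C_2=144\,C_1.$$

**Proof.** First consider one collar, with $V_0$ on the side $t=0$. Choose parallel 1-forms $\kappa,\kappa'$ of unit norm on $T$ with $\kappa(\mu)=|\mu|$ and $\kappa'(\lambda)=|\lambda|$. Choose smooth functions $\psi,\psi'$ with values in $[0,3]$ and integral 1, compactly supported in $(0,\frac12)$ and $(\frac12,1)$ respectively. Put
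$$\omega=\psi(t)\,dt\wedge\kappa,\qquad\omega'=\psi'(t)\,dt\wedge\kappa'.$$
These forms are closed, have compact support in the collar, and have norm at most 12.

Write $\kappa=\kappa_0+\kappa_1$, where $\kappa_0$ and $\kappa_1$ are parallel and $\kappa_0(\mu)=\kappa_1(\lambda)=0$. Take a compact subcollar containing both supports. Then $\kappa_0$ extends from this subcollar to a closed form over the side $V_0$, and $\kappa_1$ extends to a closed form over the side $V_1$. With $\Psi(t)=\int_0^t\psi$, the form
$$\alpha=\Psi\,\kappa_1+(\Psi-1)\,\kappa_0$$
therefore extends over $S^3$, and $d\alpha=\omega$. On the support of $\omega'$ we have $\alpha=\kappa_1$. Hence
$$|\operatorname{Lk}(\omega,\omega')|=\Bigl|\int_T\kappa_1\wedge\kappa'\Bigr|=|\kappa_1(\mu)\,\kappa'(\lambda)|=|\mu|\,|\lambda|.$$

Now construct such forms $\omega_i,\omega_i'$ in every collar. Change the sign of $\omega_i'$ if necessary, so that $\operatorname{Lk}(\omega_i,\omega_i')=|\mu_i||\lambda_i|$. For any signs $s_i=\pm1$, the forms $\sum s_i\omega_i$ and $\sum s_i\omega_i'$ have norm at most 12. The average of their linking number over all choices of signs is $\sum|\mu_i||\lambda_i|$, since the cross terms cancel. Theorem 4.2 completes the proof. $\square$

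**Theorem 5.2.** *There is a universal constant $R$ such that every hyperbolic piece $Z$ of the exterior of a link $L$ satisfies*
$$\sum_{l(\gamma)<\epsilon_0}l(\gamma)^{-1/2}\le R\,c(L)\qquad\text{and}\qquad\operatorname{sys}(Z^\circ)\ge\frac1{(R\,c(L))^2},$$
*where the sum runs over closed geodesics in $Z^\circ$. In particular, this holds for the complement of a hyperbolic link.*

**Proof.** The tubes $U_\gamma$ of Lemma 3.3 contain disjoint collars. Their natural slopes satisfy $|\lambda_\gamma|\ge\epsilon$ and $|\mu_\gamma|\ge\epsilon\,l(\gamma)^{-1/2}$. Proposition 5.1, with $f$ the identity, gives
$$\epsilon^2\sum l(\gamma)^{-1/2}\le C_2\,c(L).$$
Take $R=\max(C_2\epsilon^{-2},\epsilon_0^{-1/2})$. A shortest geodesic either occurs in the sum or has length at least $\epsilon_0$, so the second inequality follows. $\square$

**Remark.** The exponent 2 cannot be lowered. The twist knot with $n$ full twists has at most $2n+2$ crossings. Its complement is a filling of the Whitehead link complement along a slope of length comparable to $n$. By [NZ], the core of this filling has length $O(n^{-2})$.

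The proof also shows that each tube $U_\gamma$ has radius at most $\log c(L)+O(1)$, since its meridian has length $2\pi\sinh r$.

The same bound passes to images under maps of nonzero degree.

**Corollary 5.3.** *Let $K$ and $K'$ be nontrivial knots. Suppose a map $(X_K,\partial X_K)\to(X_{K'},\partial X_{K'})$ has degree $d\neq0$ and is surjective on fundamental groups. Then in every hyperbolic piece of $X_{K'}$,*
$$\sum_{l(\gamma)<\epsilon_0}l(\gamma)^{-1/2}\le \frac{R\,c(K)}{|d|}.$$

**Proof.** The image of the meridian of $K$ is peripheral and normally generates $\pi_1(X_{K'})$. So it has the form $\mu^{\pm1}\lambda^k$, and filling $X_{K'}$ along this slope gives a simply connected manifold. By Property P [KM], $k=0$. The map therefore extends to a map $N(K)\to N(K')$, giving a self-map of $S^3$ of degree $d$. Apply Proposition 5.1 as before. $\square$

Agol and Liu's finiteness theorem for quotients of a knot group also covers epimorphisms of degree zero. Our method gives no bound for those.

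We turn to characterising slopes. The following is the threshold assembled in [SW, §1.1], which incorporates earlier results of McCoy, Sorya and Wakelin. We have rounded the constants up.

**Theorem 5.4 (Sorya–Wakelin).** *Let $K$ be a nontrivial knot. Then $p/q$ is characterising for $K$ whenever $|q|>\mathcal C$, where $\mathcal C$ is given as follows.*

*(i) If $K$ is composite, then $\mathcal C=1$.*

*(ii) Suppose $K$ is prime and $X_K$ is a graph manifold. Then $K$ is obtained from a torus knot $T_{a,b}$ or a composite knot by zero or more cablings. Let the first cabling have parameters $(r,s)$, with winding number $s$. Then*
$$\mathcal C=\max\{8,\ |s|,\ |r|+|a|,\ |r|+|b|\},$$
*where undefined parameters are read as zero.*

*(iii) Otherwise, $\mathcal C$ is the largest of $34$ and the numbers*
$$\sqrt{6\sqrt3\,\Bigl(\frac{4\pi}{\operatorname{sys}(Z^\circ)}+29\Bigr)}\qquad\text{and}\qquad\sqrt3\,|\sigma|.$$
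*Here $Z$ runs over the hyperbolic JSJ pieces of $X_K$. The slope $\sigma$ runs over the longitudes of the companion knots whose exteriors are attached to $Z$, and is measured on the corresponding maximal cusp of $Z^\circ$.*

**Theorem 5.5.** *There is a universal constant $R'$ such that, for every nontrivial knot $K$, every slope $p/q$ with $|q|>R'c(K)$ is characterising for $K$.*

**Proof.** We bound $\mathcal C$ by a universal multiple of $c=c(K)$. Case (i) is immediate.

In case (ii), we use the genus formulas [Sch]
$$2g(T_{a,b})=(|a|-1)(|b|-1),\qquad 2g(C_{r,s}(J))=2|s|\,g(J)+(|r|-1)(|s|-1).$$
Here $|a|,|b|,|s|\ge2$, $r\ne0$ and $g(J)\ge1$. So cabling does not decrease genus, and each of $|a|,|b|,|r|,|s|$ is at most $2g(K)+1$. Seifert's algorithm gives $2g(K)+1\le c$. Hence $\mathcal C\le\max\{8,2c\}$.

In case (iii), Theorem 5.2 gives $1/\operatorname{sys}(Z^\circ)\le R^2c^2$, so the first displayed number is at most a universal multiple of $c$. The slope $\sigma$ is null-homologous in the companion exterior, so it is a natural slope of its cusp torus. Every slope on a maximal cusp has length at least 1, and this applies to the other natural slope. Proposition 5.1, applied to the collar in this cusp, gives $|\sigma|\le C_2c$. $\square$

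**Remark.** No sublinear threshold is possible, as examples of Brakes [Br] and Wakelin [Wa] show. Let $W_k$ be the two-component link obtained from the Borromean rings by $1/k$ surgery on one component. Splice $W_1$ to $W_2$ along a component of each. The remaining components form a link $A\cup B$ in $S^3$, with $A$ and $B$ unknotted and of linking number zero.

Performing $1/q$ surgery on $B$ turns $A$ into a knot $K_q$, and performing it on $A$ turns $B$ into a knot $K_q'$. The two knots have the same $1/q$ surgery. For $q\ge2$ they are distinct, because their innermost JSJ pieces are exteriors of double twist knots whose Alexander polynomials have leading coefficients $\pm2q$ and $\pm q$. Each knot arises from a fixed diagram by $q$ full twists, and so has $O(q)$ crossings.
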